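\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\0}{\emptyset}
\newcommand{\fld}{\Bbbk}
\newcommand{\sm}{\setminus}
\newcommand{\HH}{\tilde{H}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\link}{link}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}

\begin{document}
\title[Two-dimensional Cohen--Macaulay complexes]{Two-dimensional Cohen--Macaulay complexes are partitionable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
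Stanley conjectured that Cohen--Macaulay simplicial complexes are partitionable. Duval, Goeckner, Klivans and Martin disproved this in dimension three, leaving dimension two as the only open case. We prove the conjecture in dimension two. It follows that Stanley's depth conjecture holds for Stanley--Reisner rings of depth at most three, and this range is best possible. We also show that in dimension three partitionability is NP-complete, even for constructible balls.
\end{abstract}
\maketitle

\section{Introduction}

The $h$-vector of a Cohen--Macaulay simplicial complex is nonnegative for an algebraic reason: it is the Hilbert function of an Artinian reduction of the Stanley--Reisner ring. For a shellable complex there is also a combinatorial reason. The faces fall into disjoint intervals $[R,F]$, one for each facet $F$, and $h_k$ counts the intervals with $|R|=k$. Such a decomposition is called a \emph{partitioning}. Stanley \cite{Sta79} proposed in 1979 that this explanation is always available, and Garsia \cite{Gar} did so for order complexes of posets.

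\begin{conjecture}[Partitionability Conjecture]\label{conj}
If a simplicial complex is Cohen--Macaulay, then it has a partitioning.
\end{conjecture}

The conjecture holds in dimension at most one, because connected graphs are shellable. Duval, Goeckner, Klivans and Martin \cite{DGKM} found a counterexample of dimension three, and taking cones gives counterexamples in all higher dimensions. Juhnke-Kubitzke and Venturello \cite{JKV} later found a balanced one. Dimension two was left open in \cite{DGKM}. Shellings do not settle it, since a two-dimensional Cohen--Macaulay complex need not even have a constructible subdivision \cite{Hac}. The closest positive result that we know is due to Santamar\'ia-Galvis \cite{SG}, who partitioned all triangulations of the projective plane and of the dunce hat.

Our main theorem settles this last case.

\begin{theorem}\label{main}
Every two-dimensional simplicial complex that is Cohen--Macaulay over some field is partitionable. A partitioning can be found in polynomial time, and the facet matched to the empty face can be prescribed.
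\end{theorem}

In particular, Garsia's conjecture holds for posets whose maximal chains have three elements. Our partitionings also have the algebraic property that makes shellings useful: the minimal faces of the intervals index a basis of every Artinian reduction (Proposition~\ref{basis}).

The idea of the proof is to remove one interval $[v,T]$ at a time, where $v$ is a vertex and $T$ is a triangle, so that what is left is always an acyclic \emph{relative} complex. When no vertices remain, a nonzero determinant matches the remaining edges with the remaining triangles. That last step is familiar from the decomposition theorems of Stanley \cite{Sta93} and Duval \cite{Duv}. The new ingredient is Lemma~\ref{key}, which says that the process never gets stuck. We attach to each candidate interval a rational number, nonzero only if the interval can be removed, and a trace computation shows that these numbers add up to a positive integer.

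The Partitionability Conjecture is a special case \cite{HJY} of Stanley's Depth Conjecture \cite{Sta82}, which asserts that $\sdepth M\geq\depth M$ for finitely generated multigraded modules $M$ over a polynomial ring $S$. For monomial quotient rings this is known when the depth is at most one \cite{HJZ}, and the ring in \cite{DGKM} has depth four and Stanley depth three. We close the gap in the squarefree case.

\begin{theorem}\label{depth}
If $J\subsetneq I\subseteq S$ are squarefree monomial ideals, then
\[\sdepth I/J\ \geq\ \min(\depth I/J,\,3).\]
\end{theorem}

Finally, one may hope to rescue Conjecture~\ref{conj} in dimension three by a stronger topological hypothesis, or at least to describe the exceptions. The following theorem rules out an efficient description, unless $\mathrm{P}=\mathrm{NP}$, even when the topology is trivial.

\begin{theorem}\label{hard}
For each fixed $d\geq3$, deciding partitionability is NP-complete, even for constructible simplicial $d$-balls.
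\end{theorem}

Woodroofe \cite{Woo} recently proved NP-completeness for general pure complexes of dimension at least two. His complexes are never Cohen--Macaulay, and Theorem~\ref{main} explains why homology is unavoidable in dimension two. Kleinschmidt and Onn conjectured that the problem remains NP-complete for pseudomanifolds (see \cite{KO} and \cite[\S1]{Woo}). Theorem~\ref{hard} confirms this for pseudomanifolds with boundary in dimensions three and higher. The corresponding theorem for shellability of balls is due to Pat\'ak and Tancer \cite{PT}.

\section{Preliminaries}

\subsection{Relative complexes and partitionings}
All complexes are finite, and we write $uvw$ for the face $\{u,v,w\}$. Our general reference is \cite{Sta96}. A \emph{relative complex} is a family $\Phi$ of sets such that $\rho\subseteq\sigma\subseteq\tau$ and $\rho,\tau\in\Phi$ imply $\sigma\in\Phi$. Equivalently, $\Phi=(\Delta,\Gamma):=\Delta\sm\Gamma$ for a simplicial complex $\Delta$ and a possibly void subcomplex $\Gamma$. We put
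\[V(\Phi)=\{v : \{v\}\in\Phi\}.\]
A vertex of a face of $\Phi$ need not belong to $V(\Phi)$. For $\sigma\in\Delta$, the link $\link_\Phi(\sigma)$ is the relative complex $(\link_\Delta(\sigma),\link_\Gamma(\sigma))$.

Over a field $\fld$, the chain group $C_i(\Phi)$ has as a basis the $i$-dimensional faces of $\Phi$, each with a fixed orientation. The map $\partial$ is the simplicial boundary with all terms outside $\Phi$ omitted, and its homology is $\HH_i(\Phi;\fld)$. By the universal coefficient theorem, $\HH_i(\Phi;\fld)=0$ implies $\HH_i(\Phi;\Qq)=0$.

For $R\subseteq F$, let $[R,F]=\{\sigma: R\subseteq\sigma\subseteq F\}$. Such an interval is closed under intersection. A \emph{partitioning} of a pure relative complex is a decomposition into disjoint intervals $[R,F]$ in which every $F$ is a facet. The sets $R$ are its \emph{restriction faces}.

\subsection{Cohen--Macaulayness and depth}
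A $d$-dimensional complex $\Delta$ is \emph{Cohen--Macaulay} over $\fld$ if $\HH_i(\link_\Delta(\sigma);\fld)=0$ whenever $\sigma\in\Delta$ and $i<d-|\sigma|$. Such a complex is pure and \emph{strongly connected}: any two facets are joined by a sequence of facets in which consecutive terms differ in one vertex \cite[Proposition~11.7]{Bjo}.

The \emph{constructible} complexes are defined recursively. Simplices are constructible, and so is the union of two constructible $d$-complexes whose intersection is a constructible $(d-1)$-complex. Shellable complexes are constructible, and constructible complexes are Cohen--Macaulay. Triangulated discs and $2$-spheres are shellable.

Let $S=\fld[x_1,\dots,x_n]$ and $x^\sigma=\prod_{v\in\sigma}x_v$. Squarefree monomial ideals $J\subsetneq I$ determine the relative complex $\Phi=\{\sigma: x^\sigma\in I\sm J\}$. By Hochster's formula for relative complexes (see \cite[\S1]{AS}), $\depth I/J\geq s$ if and only if
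\begin{equation}\label{hochster}
\HH_i(\link_\Phi(\sigma);\fld)=0\quad\text{for all $\sigma$ and all } i<s-1-|\sigma|.
\end{equation}

\section{The conjecture in dimension two}

We first prove a criterion for relative complexes, and then apply it to Cohen--Macaulay complexes. Until Section~\ref{cm}, $\Phi$ is a relative complex of dimension at most two with $\0\notin\Phi$.

\begin{definition}
We call $\Phi$ \emph{accessible} if, for every nonempty $W\subseteq V(\Phi)$, some triangle of $\Phi$ has exactly one vertex in $W$.
\end{definition}

Let $W\subseteq V(\Phi)$, and let $u\notin W$ be any vertex, not necessarily in $V(\Phi)$. Let $\alpha_{u,W}$ be the linear functional on $C_1(\Phi)$ that takes the value $1$ on each edge oriented from $u$ to a vertex of $W$, and vanishes on the edges that do not join $u$ to $W$. If $T\in\Phi$ is a triangle, then every edge of $T$ that meets $W$ belongs to $\Phi$. Hence
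\begin{equation}\label{alpha}
\alpha_{u,W}(\partial T)=
\begin{cases}
\pm1&\text{if $u\in T$ and $|T\cap W|=1$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\begin{lemma}\label{key}
Suppose that $\HH_1(\Phi;\Qq)=\HH_2(\Phi;\Qq)=0$, and that some triangle of $\Phi$ has exactly one vertex in $V(\Phi)$. Then there is a triangle $T\in\Phi$ with $T\cap V(\Phi)=\{v\}$ such that
\[\Phi'=\Phi\sm[v,T]\]
is a relative complex with $\HH_1(\Phi';\Qq)=\HH_2(\Phi';\Qq)=0$.
\end{lemma}

\begin{proof}
We use rational coefficients. Let $Z\subseteq C_1(\Phi)$ be the space of cycles. By hypothesis, $\partial\colon C_2(\Phi)\to Z$ is an isomorphism. Call its inverse $\gamma$, and put
\begin{align*}
\EE&=\{\text{edges of $\Phi$ with no vertex in $V(\Phi)$}\},\\
\TT&=\{\text{triangles of $\Phi$ with at most one vertex in $V(\Phi)$}\}.
\end{align*}
Let $\pi\colon C_1(\Phi)\to\Qq\EE$ be the coordinate projection. Each edge in $\EE$ is a cycle, so $\Qq\EE\subseteq Z$. A triangle $T\notin\TT$ has no edge in $\EE$, so $\pi\partial T=0$. For $T\in\TT$, define
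\[z_T=\partial T-\pi\partial T\in Z,\qquad q_T=\text{the coefficient of $T$ in $\gamma(z_T)$}.\]
If $T$ has no vertex in $V(\Phi)$, then $z_T=0$. If $T=uvw$ and $T\cap V(\Phi)=\{v\}$, then $z_T$ is, up to sign, the path from $u$ through $v$ to $w$.

Consider the endomorphism $\gamma\pi\partial$ of $C_2(\Phi)$. It is a projection onto $\gamma(\Qq\EE)$, so its trace is $|\EE|$. Its diagonal entry at a triangle $T\notin\TT$ is $0$. Its diagonal entry at $T\in\TT$ is $1-q_T$, because $\gamma\pi\partial T=T-\gamma(z_T)$. Therefore
\begin{equation}\label{trace}
\sum_{T\in\TT}q_T=|\TT|-|\EE|.
\end{equation}

Next we show that the right side is positive. Choose a triangle $T_0$ with exactly one vertex in $V(\Phi)$, choose $u_0\in T_0\sm V(\Phi)$, and let $\alpha=\alpha_{u_0,V(\Phi)}$. Then $\alpha$ vanishes on $\EE$, and $\alpha(z_{T_0})=\pm1$. Thus $(\pi,\alpha)\colon Z\to\Qq\EE\oplus\Qq$ is surjective, and so is
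\[(\pi\partial,\alpha\partial)\colon C_2(\Phi)\to\Qq\EE\oplus\Qq.\]
By \eqref{alpha}, this map vanishes on every triangle outside $\TT$. Hence $|\TT|\geq|\EE|+1$.

It now follows from \eqref{trace} that $q_T\neq0$ for some $T\in\TT$. In particular $z_T\neq0$, so $T=uvw$ with $T\cap V(\Phi)=\{v\}$. The family $\Phi'$ is obtained by deleting $v$, $uv$, $vw$ and $T$. It is a relative complex, because the deleted edges have no endpoint in $V(\Phi')$.

Let $Z'$ be the space of $1$-cycles of $\Phi'$. Forgetting the coordinates $uv$ and $vw$ defines a map $Z\to Z'$ with kernel $\Qq z_T$. This map is onto: the boundary in $\Phi$ of an element of $Z'$ is a multiple of $v$, which can be cancelled using the edge $uv$. Since $q_T\neq0$, the cycle $z_T$ and the boundaries of the triangles other than $T$ form a basis of $Z$. The images of those boundaries therefore form a basis of $Z'$. In other words, $\partial\colon C_2(\Phi')\to Z'$ is an isomorphism.
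\end{proof}

\begin{theorem}\label{criterion}
If $\Phi$ is accessible and $\HH_1(\Phi;\fld)=0$ for some field $\fld$, then $\Phi$ is a disjoint union of intervals whose maximal elements are triangles.
\end{theorem}

\begin{proof}
We remove intervals in three stages.

First, suppose that there is a nonzero $2$-cycle $c$ over $\fld$. Remove the interval $[T,T]$ for one triangle $T$ in the support of $c$. The space of $1$-boundaries does not change, so neither does $\HH_1$. The complex also remains accessible. Indeed, suppose that $W\subseteq V(\Phi)$ and $|T\cap W|=1$, and take $u\in T\sm W$. Since $\alpha_{u,W}(\partial c)=0$, equation \eqref{alpha} shows that another triangle in the support of $c$ has exactly one vertex in $W$. After repeating this step, we may assume that $\HH_1$ and $\HH_2$ vanish over $\fld$, and hence over $\Qq$.

Second, suppose that $V(\Phi)\neq\0$. Accessibility for $W=V(\Phi)$ allows us to apply Lemma~\ref{key} and remove an interval $[v,T]$. The complex $\Phi'$ is again accessible, because the deleted triangle has no vertex in $V(\Phi')$. We repeat this step until no vertices remain.

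Third, if $V(\Phi)=\0$, then $\partial\colon C_2(\Phi)\to C_1(\Phi)$ is an isomorphism over $\Qq$. A nonzero term in its determinant gives a bijection $e\mapsto T_e$ from edges to triangles with $e\subset T_e$. The intervals $[e,T_e]$ complete the decomposition.
\end{proof}

\subsection{Cohen--Macaulay complexes}\label{cm}
The criterion gives more than Theorem~\ref{main}, and we will use the stronger form in Section~\ref{three}.

\begin{theorem}\label{extend}
Let $\Delta$ be a two-dimensional complex that is Cohen--Macaulay over $\fld$, and let $\Gamma$ be a connected subcomplex containing an edge. Then $(\Delta,\Gamma)$ is partitionable.
\end{theorem}

\begin{proof}
Since $\HH_1(\Delta;\fld)=\HH_0(\Gamma;\fld)=0$, the long exact sequence gives $\HH_1(\Delta,\Gamma;\fld)=0$. Let $W$ be a nonempty set of vertices of $\Delta$ outside $\Gamma$. A triangle containing an edge of $\Gamma$ has at most one vertex in $W$, and some triangle has at least one. Join the two by a sequence of triangles in which consecutive terms share an edge. The number of vertices in $W$ changes by at most one at each step, so it equals one for some triangle. That triangle is not in $\Gamma$. Thus $(\Delta,\Gamma)$ is accessible, and Theorem~\ref{criterion} applies.
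\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $F_0$ be any facet, and apply Theorem~\ref{extend} with $\Gamma=[\0,F_0]$. For the algorithm we may take $\fld=\Qq$. Each step in the first two stages of the proof of Theorem~\ref{criterion} removes a triangle, and requires only linear algebra with submatrices of the boundary matrices. The third stage is a bipartite matching problem.
\end{proof}

Kind and Kleinschmidt \cite{KK} showed that the restriction faces of a shelling give a basis of every Artinian reduction of the Stanley--Reisner ring $\fld[\Delta]$. In dimension two, this conclusion does not require shellability.

\begin{proposition}\label{basis}
Let $\Delta$ be two-dimensional and Cohen--Macaulay over $\fld$. Then $\Delta$ has a partitioning $\bigsqcup_i[R_i,F_i]$ such that the monomials $x^{R_i}$ form a basis of $\fld[\Delta]/(\Theta)$ for every linear system of parameters $\Theta=(\theta_1,\theta_2,\theta_3)$.
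\end{proposition}

\begin{proof}
Use the partitioning constructed above, with the first stage carried out over $\fld$. Let $\lambda_y\in\fld^3$ be the vector of coefficients of $x_y$ in $\Theta$. By \cite[Lemma~III.2.4]{Sta96}, the three vectors belonging to any triangle are independent, and $A=\fld[\Delta]/(\Theta)$ is spanned by the monomials $x^\sigma$ with $\sigma\in\Delta$. Since $\dim_\fld A$ is the number of facets, it suffices to show that each $x^\sigma$ lies in the span $A'$ of the $x^{R_i}$.

If $T$ is a triangle and $u\in T$, then some linear combination of $\Theta$ restricts to $x_u$ on $T$. Hence, for $\sigma\subseteq T\sm\{u\}$,
\begin{equation}\label{relation}
x^\sigma x_u\in\operatorname{span}\{x^\sigma x_y: y\notin T\}\quad\text{in }A.
\end{equation}
Every vertex outside $F_0$ is a restriction face, and \eqref{relation} with $\sigma=\0$ accounts for the vertices of $F_0$.

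Let $[v_1,T_1],[v_2,T_2],\dots$ be the intervals of the second stage, in order. An edge $v_iy$ with $y\notin T_i$ is either a restriction face or a member of some $[v_j,T_j]$ with $j>i$. By \eqref{relation} and downward induction on $i$, the monomials of the edges in $[v_i,T_i]$ lie in $A'$. One more application of \eqref{relation} accounts for the edges of $F_0$.

Finally, for each edge $uv$, the form $\sum_y\det(\lambda_u,\lambda_v,\lambda_y)x_y$ is a linear combination of $\Theta$. Multiplying it by $x_ux_v$, we see that the map from $2$-cochains onto $A_3$ given by $uvy\mapsto\det(\lambda_u,\lambda_v,\lambda_y)x_ux_vx_y$ vanishes on coboundaries. The triangles removed in the first stage span $\HH^2(\Delta;\fld)$, because no $2$-cycle avoids them all. They are restriction faces, so $A_3\subseteq A'$.
\end{proof}

\subsection{Stanley depth}
A \emph{Stanley decomposition} of $I/J$ is a finite decomposition $\bigoplus_i m_i\fld[Z_i]$ as a vector space, where each $m_i$ is a monomial, $Z_i$ is a set of variables, and $m_i\fld[Z_i]$ is free over $\fld[Z_i]$. The \emph{Stanley depth} $\sdepth I/J$ is the largest possible value of $\min_i|Z_i|$. Any decomposition of the associated relative complex into intervals $[R,F]$ gives a Stanley decomposition with summands $x^R\fld[x_v:v\in F]$.

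\begin{proof}[Proof of Theorem~\ref{depth}]
Let $\Phi$ be the relative complex of $I/J$, and let $s=\min(\depth I/J,3)$. It suffices to decompose the family $\Psi$ of faces of $\Phi$ of size at most $s$ into intervals whose maximal elements have size $s$. The larger faces can then be used as one-element intervals. There is nothing to prove if $s=0$.

If $\0\in\Phi$, then \eqref{hochster} shows that $\Psi$ is a Cohen--Macaulay complex of dimension $s-1\leq2$, so it is partitionable. Assume that $\0\notin\Phi$. The case $s=1$ is trivial. If $s=2$, then $\partial\colon C_1(\Phi)\to C_0(\Phi)$ is onto. A nonzero maximal minor matches the vertices to distinct edges containing them, and the other edges form one-element intervals.

Let $s=3$. Then $\HH_1(\Psi;\fld)=0$, so by Theorem~\ref{criterion} we need only check accessibility. Suppose that $W\subseteq V(\Phi)$ is nonempty and that no triangle of $\Phi$ has exactly one vertex in $W$. Let $u\notin W$ be joined to $W$ by an edge of $\Phi$. The indicator function of $W$ is then a nonzero $0$-cocycle on $\link_\Phi(u)$. By \eqref{hochster}, it is a coboundary. Hence this link contains the empty face, and all of its vertices lie in $W$. That is, $u\in V(\Phi)$ and every neighbor of $u$ lies in $W$.

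Consequently, $W$ and its neighbors form a subset of $V(\Phi)$ that is closed under adjacency. Its indicator function is a nonzero $0$-cocycle on $\Phi$, and it is not a coboundary because $\0\notin\Phi$. This contradicts \eqref{hochster}.
\end{proof}

\begin{remark}
A three-dimensional Cohen--Macaulay complex therefore has Stanley depth $4$ if it is partitionable, and exactly $3$ if it is not. For the examples in \cite{DGKM}, the value $3$ was obtained by computer.
\end{remark}

\section{Dimension three}\label{three}

We now prove Theorem~\ref{hard}. The building block is the non-partitionable relative complex of \cite[Remark~3.6]{DGKM}. We determine which faces it must borrow from a surrounding complex, and then make many copies compete for those faces. Such competition also underlies the pigeonhole argument of \cite{DGKM} and the reduction in \cite{Woo}.

\subsection{Strips and caps}
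Let $X$ and $Y$ be the complexes with facets
\[X:\ 1345,\ 1456,\ 1346,\ 1236,\ 2346;\qquad Y:\ 123,\ 234,\ 345,\ 456.\]
(In \cite{DGKM}, the vertices $1,\dots,6$ are called $4,9,8,5,7,1$.) The complex $X$ is a $3$-ball, shelled in the given order, and $Y$ is a disc in its boundary. The map $i\mapsto7-i$ preserves both. The minimal faces of $(X,Y)$ are the edges $14$, $15$, $16$, $26$, $36$, which we call \emph{chords}.

We call a copy of $Y$ a \emph{strip}, and specify it by listing its six vertices in order. Its \emph{tips} are the vertices $1$ and $6$, and its \emph{first} and \emph{last ends} are the intervals $[1,123]$ and $[6,456]$. A copy of $X$ attached along a strip is its \emph{cap}. Given a partitioning of a complex containing a cap, we say that the cap \emph{covers} a face if that face lies in the interval of one of the five facets of the cap.

\begin{lemma}\label{cap}\leavevmode
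\begin{enumerate}
\item[(i)] The union of $(X,Y)$ with either end of $Y$ is a disjoint union of five intervals whose maximal elements are the facets of $X$.
\item[(ii)] Let $\Delta\supseteq X$ be a pure $3$-complex in which no facet outside $X$ contains a chord. In any partitioning of $\Delta$, the cap $X$ covers $\0$, or covers both $1$ and $13$, or covers both $6$ and $46$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use the symmetry and the decomposition
\[(X,Y)\cup[1,123]=[1,1345]\sqcup[16,1456]\sqcup[36,1346]\sqcup[12,1236]\sqcup[26,2346].\]

For (ii), suppose that none of the three alternatives holds, and write $I_F$ for the interval of a facet $F$. The triangles $126$, $246$ and $156$ lie in only one facet each, so
\[126\in I_{1236},\qquad246\in I_{2346},\qquad156\in I_{1456}.\]
The edge $36$ belongs to $I_{2346}$, $I_{1236}$ or $I_{1346}$. In the first case, $I_{2346}$ contains $36\cap246=6$ and hence $46$, contrary to our assumption.

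In the second case, $I_{1236}$ contains $36\cap126=6$ and hence $16$. By assumption, the cap then does not cover $46$. Since $346\cap246=46$, the triangle $346$ is not in $I_{2346}$, so it is in $I_{1346}$. Since $146\cap346=46$, the triangle $146$ is not in $I_{1346}$, so it is in $I_{1456}$. But then $I_{1456}$ also contains $146\cap156=16$, which is impossible.

Thus $36\in I_{1346}$, and by symmetry $14\in I_{1346}$. This gives $\0\in I_{1346}$, a contradiction.
\end{proof}

\subsection{Gates}
For $k\in\{2,3\}$, take vertices $p_i,t_i,s_i,z_i,b_i$, with indices modulo $k$. Let $K_k$ be the union of the $k$ strips
\[Y_i=(p_i,\,t_i,\,p_{i+1},\,s_i,\,z_i,\,b_i),\]
the $k$ triangles $p_{i+1}z_it_{i+1}$ and, if $k=3$, the triangle $p_1p_2p_3$. This is a disc with interior vertices $p_i$ and boundary cycle $t_1,s_1,b_1,z_1,t_2,\dots,z_k$. Let $K^*$ be the union of $K_2$ with one more strip
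\[Y_*=(p_1,\,z_2,\,t_1,\,s_*,\,z_*,\,b_*),\]
where $s_*,z_*,b_*$ are new vertices. The first triangle of $Y_*$ already belongs to $K_2$. So $K^*$ is also a disc, whose boundary has the path $z_2,s_*,b_*,z_*,t_1$ in place of the edge $z_2t_1$. In each of these three discs, no chord is an edge, and no two of the named strips share a triangle or a chord.

A \emph{gate} $G$ is obtained by adding a collar to one of $K_2,K_3,K^*$, called its \emph{core}. Orient the boundary cycle of the core. For each vertex $y$ of this cycle, add new vertices $y^-,y^+$ and the triangle $y^-y^+y$. For each oriented edge $yw$ of the cycle, add the triangles $y^+w^-y$ and $yw^-w$. Then $G$ is a disc. Let $P$ be the path obtained from its boundary by deleting the edge $t_1^-t_1^+$. The \emph{port} of a strip $Y_i$ of the core is the edge $b_i^-b_i^+$ of $P$, and its \emph{port interval} is $[b_i,\,b_i^-b_i^+b_i]$. Here $i=*$ is allowed.

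A \emph{state} of a gate is a set of strips of the following kind. For $K_2$ and $K_3$, it consists of all the strips but one. For $K^*$, it is either $\{Y_1\}$ or $\{Y_2,Y_*\}$.

\begin{lemma}\label{gate}
For every state, $(G,P)$ has a partitioning whose intervals include the first end and the port interval of each strip in the state, and the last end of each other strip of the core.
\end{lemma}

\begin{proof}
Starting from $P$, we add triangles $uwv$ for which the edge $uw$ is already present and the vertex $v$ is new. Each such step adds the interval $[v,uwv]$. We always write the new vertex last. The first two steps use the two collar triangles at some boundary edge of the core, and they add that edge. Up to cyclic symmetry, there are four cases.
\begin{itemize}
\item For $K_2$ and the state $\{Y_1\}$, enter at the edge $t_1s_1$ and add
\[t_1s_1p_2,\quad t_1p_2p_1,\quad p_1t_1z_2,\quad p_1z_2s_2,\quad s_2z_2b_2.\]
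\item For $K^*$ and $\{Y_1\}$, do the same, and then add $z_2t_1s_*$, $t_1s_*z_*$, $s_*z_*b_*$.
\item For $K^*$ and $\{Y_2,Y_*\}$, enter at $z_2s_*$ and add
\begin{gather*}
z_2s_*t_1,\quad z_2t_1p_1,\quad p_1z_2s_2,\quad p_1s_2t_2,\\
t_2p_1p_2,\quad p_2t_2z_1,\quad p_2z_1s_1,\quad s_1z_1b_1.
\end{gather*}
\item For $K_3$ and $\{Y_1,Y_2\}$, enter at $t_2s_2$ and add
\begin{gather*}
t_2s_2p_3,\quad t_2p_3p_2,\quad p_2t_2z_1,\quad p_2z_1s_1,\quad p_2s_1t_1,\\
t_1p_2p_1,\quad p_1t_1z_3,\quad p_1z_3s_3,\quad s_3z_3b_3.
\end{gather*}
\end{itemize}
In each case the required ends have appeared. For each $Y_i$ in the state, the vertex $b_i$ is still unused, so we can add $b_i^-b_i^+b_i$. The result is a connected subcomplex $\Gamma$ of the disc $G$, and $(G,\Gamma)$ is partitionable by Theorem~\ref{extend}.
\end{proof}

\subsection{The reduction}
Satisfiability is NP-complete for formulas in conjunctive normal form with the following properties \cite{DJPSY}: the variable--clause incidence graph is planar, every clause has two or three literals, and every variable occurs exactly three times, once with one sign and twice with the other. Given such a formula, let $\varphi$ be the conjunction of two copies of it on disjoint sets of variables.

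Take disjoint gates $G_g$, with paths $P_g$: one with core $K^*$ for each variable of $\varphi$, and one with core $K_k$ for each clause of size $k$. Label the strips of each gate, and their ports, by the corresponding occurrences. In a variable gate, $Y_1$ receives the occurrence whose sign differs from the other two.

For each gate take a new vertex $c_g$. The cone $c_g*P_g$ is a disc with the ports on its boundary. For each occurrence, join its two ports by a quadrilateral, split into two triangles by a diagonal. The incidence graph is planar, and any cyclic order of at most three ports can be obtained by reflecting a disc. So we may attach the quadrilaterals in such a way that the resulting surface embeds in the $2$-sphere. Extend it to a triangulated $2$-sphere $\Sigma$. After subdividing the added faces, we may assume that the surface is an induced subcomplex of $\Sigma$. With one more new vertex $c$, put
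\[B=(c*\Sigma)\cup\bigcup_g(c_g*G_g).\]
Each ball $c_g*G_g$ meets the rest in the boundary disc $c_g*P_g$. Hence $B$ is a constructible $3$-ball, and its boundary contains all the gates and quadrilaterals.

Each quadrilateral, together with the triangles $b_i^-b_i^+b_i$ at its two ports, forms a \emph{connecting strip}. Its tips are the last tips of the two core strips for the same occurrence. Each of its chords joins one of its tips to a vertex of another gate. Thus, among all the core strips and connecting strips, no two share a triangle or a chord, and no chord is an edge of $B$.

Let $\Delta_\varphi$ be obtained from $B$ by attaching caps to all these strips, one at a time. Each cap meets the preceding complex exactly in its strip, which is a disc in the boundary of both. So $\Delta_\varphi$ is a constructible $3$-ball, and Lemma~\ref{cap}(ii) applies to every cap. The construction takes polynomial time.

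\begin{proposition}\label{reduction}
The ball $\Delta_\varphi$ is partitionable if and only if $\varphi$ is satisfiable.
\end{proposition}

\begin{proof}
Suppose first that we have a satisfying assignment. For a variable gate, let the state consist of the strips of its true occurrences. For a clause gate, let the state omit the strip of one true occurrence. Then, for every occurrence, at least one of its two core strips is in the state of its gate.

Partition each $(G_g,P_g)$ by Lemma~\ref{gate}, and replace each interval $[R,T]$ by $[R,T\cup\{c_g\}]$. Together with a shelling of $c*\Sigma$, this partitions $B$. By the choice of states, every core strip and every connecting strip has an end $[v,T]$ for which $[v,T\cup\{c_g\}]$ is one of the intervals. Choose one such end for each strip. These intervals are distinct, because strips do not share triangles. Split each of them as
\[[v,T\cup\{c_g\}]=[vc_g,T\cup\{c_g\}]\sqcup[v,T],\]
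and absorb $[v,T]$ into the cap by Lemma~\ref{cap}(i). This partitions $\Delta_\varphi$.

Conversely, suppose that $\Delta_\varphi$ has a partitioning. At most one cap covers $\0$, so we may restrict attention to a copy of the original formula in which no cap does. Call a core strip \emph{active} if its cap covers its copies of the vertex $1$ and the edge $13$. By Lemma~\ref{cap}(ii), the cap of an inactive core strip covers its last tip, and the cap of a connecting strip covers at least one of its tips. Hence, for every occurrence, at least one of its two core strips is active.

We claim that every clause gate has an inactive strip. For $K_2$, the caps of two active strips would both cover $p_1p_2$. For $K_3$, suppose that all three strips are active. Then caps cover all three edges of $T=p_1p_2p_3$. The only facet containing $T$ is $T\cup\{c_g\}$, so the restriction face of that facet is $T$ itself. Now the intervals $[R\sm\{c_g\},F\sm\{c_g\}]$, for the facets $F$ containing $c_g$, partition the link of $c_g$. The reduced Euler characteristic of this link is the number of one-element intervals, and one of these is $[T,T]$. But the link is the union of the discs $c*\link_\Sigma(c_g)$ and $G_g$ along the path $P_g$, so it is contractible. This contradiction proves the claim.

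Thus every clause has an occurrence whose strip in the variable gate is active. In a variable gate, $Y_1$ and $Y_2$ cannot both be active, because of the edge $p_1p_2$. Nor can $Y_1$ and $Y_*$, because of the vertex $p_1$. So the active strips of a variable gate all have the same sign, and making those literals true satisfies the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hard}]
In fixed dimension a partitioning can be checked in polynomial time, so the problem is in NP. Proposition~\ref{reduction} proves hardness for $d=3$. A cone over a constructible ball is a constructible ball, and a pure complex is partitionable if and only if its cone is \cite[\S2]{Woo}. This gives all $d>3$.
\end{proof}

\section{Open questions}

Although the algorithm of Theorem~\ref{main} is efficient, it chooses each triangle by inverting a boundary matrix. The proof that a choice exists uses characteristic zero in \eqref{trace}, whatever the original field was.

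\begin{question}
Can a two-dimensional Cohen--Macaulay complex be partitioned by a purely combinatorial polynomial-time algorithm, such as one based on augmenting paths?
\end{question}

Lemma~\ref{cap}(ii) depends on triangles that lie in a single facet, so our reduction does not apply to closed manifolds.

\begin{question}
Is partitionability NP-complete for simplicial $3$-spheres?
\end{question}

Finally, Theorem~\ref{main} applies to the barycentric subdivision of any two-dimensional Cohen--Macaulay complex. It does not reach the higher-dimensional cases of the following question from \cite[Remark~3.11]{JKV}.

\begin{question}
Does every Cohen--Macaulay complex become partitionable after one barycentric subdivision?
\end{question}

\end{document}
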